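\documentclass{amsart}
\title[Contractible stability manifolds]{Contractible stability manifolds in Calabi--Yau dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\hL}{\widehat{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Stab}{Stab}
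\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\begin{abstract}
Let \(\D\) be a connected 2-Calabi--Yau category with a numerical stability condition.
We prove that its stability manifold is contractible if its Mukai lattice is not of signature \((2,n)\), or if it has no spherical objects.
This gives the analogue of Bridgeland's conjecture for every K3 surface of algebraic dimension zero.
\end{abstract}

\maketitle

\section{Introduction}
Bridgeland conjectured that, for a projective K3 surface \(X\), the distinguished component of \(\Stab(X)\) is simply connected and is preserved by all auto-equivalences \cite{Bri08}.
One expects more, namely that the whole of \(\Stab(X)\) is contractible.
This fails for general triangulated categories (see \cite{Nor} and the introduction of \cite{FLL}), but it is natural to ask whether it holds for numerical stability conditions on all 2-Calabi--Yau categories.

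The known cases rest on a concrete description of the category.
We work instead from the Calabi--Yau property alone.
Say that a stability condition has a \emph{phase gap} if the phases of its semi-stable objects are not dense in \(\R\).

\begin{theorem}\label{thm:main}
Let \(\D\) be a connected 2-Calabi--Yau category with \(\Stab(\D)\neq\emptyset\).
Then \(\Stab(\D)\) is contractible, and in particular connected, in each of the following cases.
\begin{enumerate}
\item Some stability condition on \(\D\) has a phase gap.
\item The Mukai lattice of \(\D\) is not of signature \((2,n)\) for any \(n\).
\item The category \(\D\) has no spherical objects.
\end{enumerate}
\end{theorem}

Our main application is to non-algebraic K3 surfaces.
Huybrechts, Macr\`i, and Stellari proved that \(\Stab(X)\) is connected and simply connected when \(\Pic X=0\) \cite{HMS}.
In that case \(\mathcal{O}_X\) is the only spherical object up to shift.
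We allow any Picard group.

\begin{theorem}\label{thm:k3}
Let \(X\) be a non-algebraic K3 surface.
The manifold of numerical stability conditions on \(D^b(X)\) is contractible if \(X\) has algebraic dimension zero, and is empty if \(X\) has algebraic dimension one.
\end{theorem}

Case (3) of Theorem~\ref{thm:main} applies to the Kuznetsov component of a cubic fourfold whose numerical Grothendieck group has no \((-2)\)-classes.
It shows that the component constructed in \cite{BLMS} is the only one.

Theorem~\ref{thm:main} follows from Propositions~\ref{prop:dichotomy}, \ref{prop:gapped}, and~\ref{prop:nosphericals}.
Along the way, we show that the twists in the spherical simple objects of a heart of finite length generate an Artin group, and that these twists and the shift move every simple object of \(\D\) without negative self-extensions into the heart (Theorem~\ref{thm:artin}).
The heart may have infinitely many simple objects, and they need not be spherical.

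Theorem~\ref{thm:main} leaves out one case: categories of signature \((2,n)\) with dense phases and with spherical objects.
Projective K3 surfaces are of this kind.
For these, Bayer and Bridgeland proved contractibility of the distinguished component in Picard rank one \cite{BB}, and Ouchi proved that auto-equivalences act transitively on the components \cite{Ouc}.
Fan, Lee, and Li have announced contractibility of the distinguished component for categories of signature \((2,n)\) that satisfy Bridgeland's covering property \cite{FLL}.
In other signatures, earlier work concerns Kleinian singularities and quivers \cite{Bri09,IUU,BT,Ike,BDL,HW}.

We borrow several ideas.
Simplifying an object by tilting at its extreme cohomology goes back to \cite{BT,IU}; see also \cite{BDL,HW}.
Our height function is modelled on the harmonic heights in the proof of the \(K(\pi,1)\) conjecture for Artin groups \cite{OAI}.
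Propositions~\ref{prop:minima} and~\ref{prop:connected} are the counterparts of the isolated-layer obstruction and the uniqueness of sources in that paper; we give direct proofs.
We use the \(K(\pi,1)\) theorem itself once, for the vanishing of the higher homotopy groups.
The arguments about roots adapt those of \cite{Kac,CB,SY}.
For K3 surfaces, the invariance under wall-crossing in Proposition~\ref{prop:invariance} has a counterpart for counting invariants, due to Toda \cite{Tod}.

\subsection{Conventions}
We work over an algebraically closed field \(\mathbf{k}\).
A \emph{2-Calabi--Yau category} is a \(\mathbf{k}\)-linear triangulated category \(\D\) with a dg enhancement, finite dimensional spaces \(\Hom^*(E,F)\), and Serre functor \([2]\).
The Mukai pairing is \((E,F)=-\chi(E,F)\), and the \emph{Mukai lattice} \(\Lambda\) is the quotient of \(K(\D)\) by its radical.
We always assume that \(\Lambda\) is even and of finite rank, and we fix a norm on \(\Lambda_\R\).

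Two objects are \emph{orthogonal} if \(\Hom^*\) between them vanishes.
We call \(\D\) \emph{connected} if it is non-zero and is not the sum of two non-zero orthogonal subcategories.
A \emph{brick} is an object \(E\) with \(\End E=\mathbf{k}\) and \(\Hom(E,E[j])=0\) for \(j<0\).
We write \(\Stab(\D)\) for the manifold of stability conditions \(\sigma=(Z,\cP)\), in the sense of \cite{Bri07}, with central charge defined on \(\Lambda\) and with the support property.

\subsection{Outline}
Section~\ref{sec:hearts} collects facts about hearts of finite length, and Section~\ref{sec:artin} studies the action of the Artin group on them.
In Section~\ref{sec:classes}, we divide the components of \(\Stab(\D)\) into two kinds.
We prove Theorem~\ref{thm:main} in Section~\ref{sec:topology} and Theorem~\ref{thm:k3} in Section~\ref{sec:k3}.

\section{Hearts of finite length}\label{sec:hearts}
Let \(\A\subset\D\) be the heart of a bounded t-structure, of finite length, with simple objects \(S_i\) for \(i\in I\).
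Their classes \(\alpha_i\) form a basis of \(K(\D)\).
We have \((\alpha_i,\alpha_j)=\ext^1(S_i,S_j)\) for \(i\neq j\).
We also have \(\alpha_i^2\geq-2\), with equality exactly when \(S_i\) is spherical.

The spectral sequence computing \(\Hom^*(E,F)\) from the cohomology objects of \(E\) and \(F\) has three columns, so its middle column survives.
Thus
\begin{equation}\label{eqn:survive}
\Ext^1(H^jE,H^{j+q}F)\text{ is a subquotient of }\{f\colon E\to F[q+1]\mid H^*(f)=0\}.
\end{equation}

\subsection{Tilts}
For spherical \(S_i\), let \(T_i\) be the twist in \(S_i\).
It acts on \(K(\D)\) by the reflection \(s_i\) in \(\alpha_i\).
Let \(\Br\) be the Artin group with one generator \(b_i\) for each spherical \(S_i\), and with labels \(2\), \(3\), or \(\infty\) according as \((\alpha_i,\alpha_j)\) is \(0\), \(1\), or larger.
By \cite{ST}, the assignment \(b_i\mapsto T_i\) gives an action of \(\Br\) on \(\D\), up to isomorphism of functors.
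Write \(H_g^j\) for cohomology with respect to \(g\A\), and write \(g\leq h\) if \(g^{-1}h\) is a positive word.

A finite set \(J\subset I\) is of \emph{finite type} if the pairing is negative definite on \(\R^J\).
Let \(\N_J\subset\A\) be the Serre subcategory generated by the \(S_j\) for \(j\in J\), and let \(W_J\) be the Weyl group.
The subgroup \(\Br_J\subset\Br\) generated by the \(b_j\) is the Artin group of \(W_J\) \cite{Lek}, and each coset \(g\Br_J\) is a lattice for left divisibility in \(\Br_J\) \cite{Del}.
Denote by \(\dot w\in\Br_J\) the positive lift of \(w\in W_J\).
The \emph{chamber of \(w\)} is the set of \(\theta\in(\R^J)^*\) with \(\theta(w\alpha_j)\geq0\) for all \(j\in J\).

\begin{lemma}\label{lem:tilt}
Let \(J\) be of finite type and \(w\in W_J\).
\begin{enumerate}
\item We have \(\dot w\A=\langle\cF_w,\cT_w[-1]\rangle\) for a torsion pair \((\cT_w,\cF_w)\) in \(\A\) with \(\cT_w\subset\N_J\).
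Dually, \(\dot w^{-1}\A=\langle\cF[1],\cT\rangle\) for a torsion pair with \(\cF\subset\N_J\).
\item Any \(\theta\) interior to the chamber of \(w\) is negative on the non-zero objects of \(\cT_w\), and positive on those of \(\cF_w\cap\N_J\).
\item For \(M\in\A\) and \(\theta\) in the chamber of \(w\), the \(\cT_w\)-part of \(M\) minimises \(\theta\) among the subobjects of \(M\) that lie in \(\N_J\).
\end{enumerate}
\end{lemma}
\begin{proof}
The heart \(T_j\A\) is the tilt of \(\A\) that replaces \(S_j\) by \(S_j[-1]\), since its simple objects lie in that tilt.
Suppose (1) holds for \(w\), and \(ws_j\) is longer than \(w\).
The simple object \(\dot wS_j\) lies in \(\cF_w\) or in \(\cT_w[-1]\).
Its class is a positive root, so it lies in \(\cF_w\cap\N_J\).
Tilting at it gives (1) for \(ws_j\).
Part (2) holds because \(\cT_w[-1]\) and \(\cF_w\cap\N_J\) lie in \(\dot w\N_J\), whose simple objects have classes \(w\alpha_j\).
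Part (3) follows from (2).
\end{proof}

\begin{lemma}\label{lem:meet}
Let \(J\) be of finite type and \(E\in\D\).
In any coset of \(\Br_J\), the set of \(g\) with \(H_g^{>0}(E)=0\) is upward closed and closed under meets.
\end{lemma}
\begin{proof}
If \(g\) is in the set, then so is \(gb_j\).
The element \(gb_j^{-1}\) is in the set exactly when \(gS_j\) is not a quotient of \(H^0_g(E)\).
If this holds for two indices \(i,j\), then \(H_g^0(E)\) has no non-zero quotient in \(g\N_{\{i,j\}}\), so \(gb_i^{-1}\wedge gb_j^{-1}\) is in the set by Lemma~\ref{lem:tilt}.
Given \(g,h\) in the set, apply the diamond lemma to the members of the set in the finite interval \([g\wedge h,g\vee h]\).
There is a unique minimal one, and it must be \(g\wedge h\).
\end{proof}

\subsection{Bricks}
Let \(\mathfrak{B}\subset K(\D)\) be the set of classes of bricks in \(\A\).
Call \(x\) \emph{dominant} if \((x,\alpha_i)\geq0\) for all \(i\).
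If \(x\in\mathfrak{B}\) and \((x,\alpha_i)<0\), then \(S_i\) is spherical and occurs in \(x\).

\begin{lemma}\label{lem:bricks}
\begin{enumerate}
\item If \(S_i\) is spherical and \(E\not\cong S_i\) is a brick in \(\A\), then \(T_iE\) or \(T_i^{-1}E\) lies in \(\A\).
So \(s_i\) preserves \(\mathfrak{B}\setminus\{\alpha_i\}\).
\item If \(x,y\in\mathfrak{B}\) have non-negative squares, then \((x,y)\geq0\).
\item Let \(\delta,y\in\mathfrak{B}\), where \(\delta^2=-2\) and \(\delta\) has length \(\ell\).
Then \(y+(y,\delta)\delta\in\mathfrak{B}\), unless \(y=s_{i_1}\cdots s_{i_r}\alpha_{i_0}\) with \(r<2\ell\) and all the \(S_{i_m}\) spherical and occurring in \(\delta\).
\end{enumerate}
\end{lemma}
\begin{proof}
One of \(\Hom(E,S_i)\) and \(\Hom(S_i,E)\) vanishes, so \(E\) lies in one of the two tilts at \(S_i\).
This proves (1).
For (2), reflect \(x\) and \(y\) together, shortening \(x\) until it is dominant.
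For (3), shortening \(\delta\) in the same way ends at a simple class.
This writes the reflection in \(\delta\) as a product of fewer than \(2\ell\) reflections \(s_i\), to which we apply (1) in turn.
\end{proof}

For \(\theta\colon K(\D)\to\R\), an object of \(\A\) is \emph{\(\theta\)-semi-stable} if \(\theta\) vanishes on it and is non-positive on its subobjects.

\begin{proposition}\label{prop:king}
If \(x\in\mathfrak{B}\) and \(\theta(x)=0\), then there is a \(\theta\)-semi-stable object of class \(x\).
\end{proposition}
\begin{proof}
We induct on the length of \(x\); simple classes are clear.
There are finitely many classes \(0\leq y\leq x\).
After perturbing \(\theta\), we may assume that it vanishes only on those proportional to \(x\).

Suppose \((x,\alpha_i)<0\).
By induction, there is a \(\theta s_i\)-semi-stable object \(E\) of class \(s_ix\).
Assume \(\theta s_i(\alpha_i)<0\); the other case is dual.
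Then \(\Hom(E,S_i)=0\), so \(T_iE\in\A\).
For \(F\subset T_iE\), the object \(T_i^{-1}F\) lies in \(\A\), and the kernel of \(T_i^{-1}F\to E\) is a sum of copies of \(S_i\).
Hence \(\theta(F)\leq0\), and \(T_iE\) is \(\theta\)-semi-stable.

Suppose \(x=\sum x_i\alpha_i\) is dominant.
Its support is connected.
It suffices to treat the primitive vector on its ray, which we rename \(x\).
For \(y=\sum t_ix_i\alpha_i\) with \(0<y<x\), we have
\[
(y,x-y)=\sum_i t_i(1-t_i)x_i(x,\alpha_i)+\frac12\sum_{i,j}(t_i-t_j)^2x_ix_j(\alpha_i,\alpha_j)>0.
\]
Choose \(E\) of class \(x\) so that the maximum of \(\theta\) on its subobjects is least, and let \(F\subset E\) attain this maximum.
If \(\theta(F)>0\), the inequality gives a non-split extension \(0\to E/F\to E'\to F\to0\).
The function \(\theta\) is negative on the non-zero subobjects of \(E/F\), and less than \(\theta(F)\) on the proper subobjects of \(F\).
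So a subobject of \(E'\) with \(\theta\geq\theta(F)\) would split the extension.
Thus \(E'\) contradicts the choice of \(E\).
\end{proof}

\section{The action of the Artin group}\label{sec:artin}
A \emph{connected semi-brick} is a non-zero finite direct sum \(G\) of bricks such that \(\Hom(G,G[j])=0\) for \(j<0\), the algebra \(\End G\) is semi-simple, and \(G\) is not a sum of two non-zero orthogonal objects.
A heart of finite length is \emph{supported} if there is \(B\in\Lambda_\R^*\) with \(B(S)\geq\|S\|>0\) for all its simple objects \(S\).

\begin{theorem}\label{thm:artin}
Let \(\D\) be connected, and let \(\A\) be a heart of finite length.
\begin{enumerate}
\item Every connected semi-brick lies in \(g\A[n]\) for some \(g\in\Br\) and \(n\in\Z\).
\item If \(\Lambda\) has a vector of positive square and \(g\A=\A[n]\), then \(g=1\) and \(n=0\).
If \(I\) is of finite type and \(g\A=\A\), then \(g=1\).
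\item If \(\A\) is supported, then every supported heart is of the form \(g\A[n]\).
\end{enumerate}
\end{theorem}

An object of \(\D\), or an element of \(\Br\), involves only finitely many of the \(S_i\).
So for (1) and (2) we may pass to the subcategory generated by a large finite connected set of them.
Until the proof of (3), we assume that \(I\) is finite, and we fix a connected semi-brick \(G\).

\subsection{The height function}
For \(c\in\R^I\), define the functional \(B_c\) by \(B_c(\alpha_i)=1+(c,\alpha_i)\).
Consider the rational polyhedron
\[P=\{c\in\R^I\mid c_i\geq0\text{ and }B_c(\alpha_i)\geq0\text{ for all }i\},\]
and set \(J(c)=\{j\mid B_c(\alpha_j)=0\}\).
The restriction of \(c\) to \(J(c)\) pairs negatively with \(\alpha_j\) for each \(j\in J(c)\).
So \(c_j>0\) for these \(j\), and \(J(c)\) is of finite type by the Perron--Frobenius theorem.

Let \(Y\) be the quotient of \(\Br\times P\) in which \((g,c)=(g',c)\) if \(g^{-1}g'\in\Br_{J(c)}\).
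The \emph{cells} of \(Y\) are the sets \(g\times P\).
By a \emph{path} we mean a finite chain of segments, each in a cell.
Any two points of \(Y\) are joined by a path, since \(J(\alpha_j/2)=\{j\}\) for spherical \(S_j\).
A cell that contains the midpoint of a segment contains the segment.

Fix integers \(a<b\).
Call \(g\) \emph{admissible} if \(H_g^j(G)=0\) for \(j\notin[a,b]\), and let \(Y^{[a,b]}\) be the union of the cells of admissible elements.
Let \(x(g)\in\Z^I\) record the multiplicities of the objects \(gS_i\) in \(H^b_g(G)\).
Its coordinates outside \(J\) depend only on \(g\Br_J\).
So the \emph{height}
\[h(g,c)=B_c(x(g))\]
is a well-defined non-negative function on \(Y^{[a,b]}\).
On each face of a cell, it attains its minimum at a vertex.
Its values at vertices lie in a discrete subgroup of \(\R\).

For \(p\in Y^{[a,b]}\), let \(D(p)\) be the set of points of height less than \(h(p)\) in the admissible cells containing \(p\).
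We call \(p\) a \emph{local minimum} if \(D(p)\) is empty.
Until the end of \S\ref{sec:descending}, we shift \(G\) so that \(b=0\).

\begin{lemma}\label{lem:prepare}
Let \(g\) be admissible, \(J\) of finite type, and \(a\leq l<0\).
Suppose \(H^i_g(G)\) is orthogonal to \(g\N_J\) for all \(i<l\).
Then there is an admissible \(g'\in g\Br_J\) with \(H^i_{g'}(G)=H^i_g(G)\) for \(i<l\) and \(\Hom(g'\N_J,H^l_{g'}(G))=0\).
\end{lemma}
\begin{proof}
Assume \(g=1\).
Take \(w\in W_J\) of maximal length such that \(g'=\dot w^{-1}\) is admissible, and write \(g'\A=\langle\cF[1],\cT\rangle\).
The cohomology of \(G\) below degree \(l\) is unchanged, and \(H^l_{g'}(G)\) lies in \(\cT\).

Suppose \(S=g'S_j\) embeds in \(H^l_{g'}(G)\) for some \(j\in J\).
Then \(S\notin\cF[1]\), so \(w^{-1}\alpha_j\) is positive and \(s_jw\) is longer than \(w\).
By orthogonality, the embedding lifts to a map \(S\to G[l]\).
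If \(S\) were a quotient of \(H^0_{g'}(G)\), the composite \(G\to S\to G[l]\) would be non-zero on cohomology, which is impossible.
So \(g'b_j^{-1}\) is admissible, contradicting maximality.
\end{proof}

Call \(g\) \emph{prepared for \(J\)} if \(g\dot w\) is admissible for all \(w\in W_J\).
By the case \(l=a\) of Lemma~\ref{lem:prepare}, a coset of \(\Br_J\) with an admissible element has a prepared element.
If \(h(g,c)=0\) and \(g\) is prepared for \(J(c)\), then the longest element \(w\) gives \(H^0_{g\dot w}(G)=0\).
Therefore
\begin{equation}\label{eqn:zero}
h^{-1}(0)=Y^{[a,b-1]}.
\end{equation}

We now describe \(h\) near \(p=(g,c)\).
Set \(J=J(c)\).
For admissible \(e\in g\Br_J\), write \(x(e)=\bar x+x^\perp(e)\), where \(\bar x\) is orthogonal to \(\R^J\) and \(x^\perp(e)\in\R^J\).
The vector \(\bar x\) does not depend on \(e\).
A point \(c'\in P\) near \(c\) has coordinates \(\gamma_i=c_i'-c_i\) for \(i\notin J\) and \(y_j=B_{c'}(\alpha_j)\) for \(j\in J\).
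The only constraints are \(y_j\geq0\), and \(\gamma_i\geq0\) when \(c_i=0\).
In these coordinates,
\begin{equation}\label{eqn:local}
h(e,c')-h(p)=\sum_{i\notin J}\gamma_i(\alpha_i,\bar x)+f(e,y),\qquad f(e,y)=\sum_{j\in J}y_jx_j^\perp(e).
\end{equation}
Define a convex function on \((\R^J)^*\) by
\[f_e(\theta)=\max_X\theta\big(x^\perp(e)-[X]\big),\]
where \(X\) runs over the subobjects of \(H_e^0(G)\) in \(e\N_J\), and classes are written in the basis \(eS_i\).
By Lemma~\ref{lem:tilt}, if \(e\dot w\) is admissible and \(\theta\) is in the chamber of \(w\), then
\begin{equation}\label{eqn:apartment}
f_e(\theta)=f(e\dot w,y)\quad\text{for }y_j=\theta(w\alpha_j).
\end{equation}

\subsection{Local minima}
\begin{proposition}\label{prop:minima}
Every local minimum of positive height lies in a cell \(g\times P\) with \(G\in g\A\).
\end{proposition}
\begin{proof}
Let \(p\) be such a point.
By \eqref{eqn:local}, the vector \(\bar x\) is dominant, and all \(x_j^\perp(e)\) are non-negative.
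If one of them vanishes, increasing \(y_j\) slightly gives a local minimum with a smaller \(J\), all of whose cells contain \(p\).
So we may assume that they are all positive.

We claim that, for a suitable admissible \(e\in g\Br_J\), each \(H^l_e(G)\) with \(l<0\) is orthogonal to \(e\N_J\) and to \(M=H^0_e(G)\).
Suppose this holds below degree \(l\).
Change \(e\) as in Lemma~\ref{lem:prepare}.
This alters \(M\) only by shifts of objects of \(e\N_J\), so the hypothesis persists.
Now \(e\) is prepared for \(J\), so \(f_e(\theta)>0\) for all \(\theta\neq0\) by \eqref{eqn:apartment}.

Set \(U=H_e^l(G)\).
By \eqref{eqn:survive}, we have \(\Ext^1(M,U)=0\).
For \(l=-1\), this uses that the endomorphisms of \(G\) vanishing on cohomology form a nilpotent ideal, which must be zero.
For \(X\subset M\) in \(e\N_J\), we have \(\Hom(X,U)=0\), and hence \(\Ext^1(M/X,U)=0\).
Let \(\theta\) be the restriction of \((-,U)\) to \(\R^J\).
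Then
\[0\geq\max_X\,(M/X,U)=(\bar x,U)+f_e(\theta).\]
As \((\bar x,U)\geq0\), we get \(\theta=0\) and \((M/X,U)=0\) for all \(X\).
So every \(M/X\) is orthogonal to \(U\), and so is every composition factor of every \(X\).
Each \(eS_j\) is such a factor; otherwise \(f_e\) would be negative at minus the \(j\)th coordinate function.
This proves the claim.

Thus \(G\) is the orthogonal sum of \(M\neq0\) and its truncation in negative degrees.
Since \(G\) is connected, \(G=M\).
\end{proof}

\subsection{Descending directions}\label{sec:descending}
\begin{proposition}\label{prop:connected}
Any two points of \(D(p)\) are joined by a path in \(D(p)\).
\end{proposition}
\begin{proof}
Let \(\mathcal{K}\) be the cone of pairs \((e,y)\) in \eqref{eqn:local}, glued as in \(Y\).
It suffices to show that \(\{f<0\}\subset\mathcal{K}\) is empty or connected.
Indeed, we can move any point of \(D(p)\) radially until it is close to \(p\).
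If the first term of \eqref{eqn:local} is never negative, we contract \(\gamma\) to zero.
Otherwise, we move \(\gamma\) in a negative direction until this term dominates, and contract \(y\) to zero.

Give \((\R^J)^*\) the norm dual to \(-(\ ,\ )\), and set \(\Phi=f+|y|^2/2\).
The minima of \(\Phi\) on the cells of \(\mathcal{K}\) are rational with bounded denominators.
They are bounded below because \(x(e)\geq0\), and above by \(0\).
So they take finitely many values.
As \(\{f<0\}\) is convex in each cell, each of its components contains a local minimum of \(\Phi\).
We prove that any two non-zero local minima \((e,y)\) and \((e',y')\) are equal.

Let \(J'=\{j\mid y_j=0\}\).
Choose \(e\) prepared for \(J'\), and choose \(e'\) similarly.
By Lemma~\ref{lem:meet}, the meet \(m=e\wedge e'\) is admissible; the condition in degrees below \(a\) is downward closed.
If \(m\leq eb_j^{-1}\) for some \(j\in J'\), replace \(e\) by \(eb_j^{-1}\).
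The new element is still prepared, because \(eb_j^{-1}\Delta\leq e\Delta\) for the lift \(\Delta\) of the longest element of \(W_{J'}\).
So we may assume that no positive word for \(m^{-1}e\) ends in a letter from \(J'\).

We claim that \(m^{-1}e=\dot u\) for some \(u\in W_J\).
To ease notation, assume \(e=1\) and set \(M=H^0(G)\).
The chambers of \(W_{J'}\) cover a neighbourhood of \(y\).
So \(y\) minimises the convex function \(f_e(\theta)+|\theta|^2/2\).
For \(N\in\N_J\), differentiating in the direction \((-,N)\) gives
\begin{equation}\label{eqn:equilibrium}
\max\{(M/X,N)\mid X\subset M,\ X\in\N_{J'}\}\geq y(N).
\end{equation}

If the claim fails, a positive word for \(m^{-1}\) ends in \(b_i\dot w\), where \(s_iw\) is shorter than \(w\).
Both \(\dot w^{-1}\) and \(\dot w^{-1}b_i^{-1}\) lie above \(m\), so \(\Hom(G,\dot w^{-1}S_i)=0\).
Write \(\dot w^{-1}\A=\langle\cF[1],\cT\rangle\).
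Since \(w^{-1}\alpha_i\) is negative, \(\dot w^{-1}S_i=N[1]\) for some \(N\in\cF\).
For \(j\in J'\), the root \(w\alpha_j\) is positive, so \(S_j\notin\cF\).
Hence \(\Hom(\N_{J'},N)=0\), and in particular \(y(N)>0\).
By \eqref{eqn:equilibrium}, we have \(\Ext^1(M/X,N)\neq0\) for some \(X\in\N_{J'}\).
But the maps
\[\Ext^1(M/X,N)\to\Ext^1(M,N)\to\Hom(G,N[1])\]
are injective.
This contradiction proves the claim.

The element \(u\) is shortest in \(uW_{J'}\).
So, under \eqref{eqn:apartment} for \(m\), the chambers of \(uW_{J'}\) correspond to the admissible cells \(e\dot w\) with \(w\in W_{J'}\).
Thus \((e,y)\) corresponds to a local minimum of the strictly convex function \(f_m(\theta)+|\theta|^2/2\).
The same holds for \((e',y')\), so the two points coincide.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:artin}}
\begin{proof}[Proof of (1)]
Choose \([a,b]\) shortest with \(Y^{[a,b]}\neq\emptyset\).
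If \(a<b\), the height attains its minimum, and either \eqref{eqn:zero} or Proposition~\ref{prop:minima} gives a shorter interval.
\end{proof}

\begin{proof}[Proof of (2)]
Suppose \(I\) is of finite type and \(g\A=\A\).
Apply Lemma~\ref{lem:meet} to \(E=\bigoplus S_i\).
The set described there contains \(g\) and has \(1\) as a minimal element.
So \(g\geq1\).
Likewise \(g^{-1}\geq1\), and hence \(g=1\).

Suppose there is a vector of positive square and \(g\A=\A[n]\).
By the Perron--Frobenius theorem, there are integers \(m_i>0\) such that \(G=\bigoplus S_i^{m_i}\) has \((G,S_i)>0\) for all \(i\).
If \(G\in e\A[-b]\), then \(e\A=\A[b]\), and \(h\) has a strict minimum on \(e\times P\) at \((e,0)\).
This point lies in no other cell.
So, by Proposition~\ref{prop:minima}, all local minima of positive height are strict.

Join \((1,0)\) to \((g,0)\) by a path in \(Y^{[a,b]}\), where \(a\leq0\leq b\).
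Suppose \(b>0\) and \(g\neq1\).
Replace each corner of the path by a lowest vertex of the smallest face containing it, and delete repetitions.
Among paths of this kind, take one whose maximal height \(c\) is least.

Suppose \(c>0\).
No point of height \(c\) on the path is a strict local minimum, so none is a local minimum.
None is an end-point either, as each end-point has height zero or is a strict local minimum.
If a segment \([p,p']\) has constant height \(c\), and \(q\) is its midpoint, then \(\emptyset\neq D(q)\subset D(p)\cap D(p')\).
So Proposition~\ref{prop:connected} lets us re-route the path below height \(c\), a contradiction.

Hence \(c=0\), and the path lies in \(Y^{[a,b-1]}\) by \eqref{eqn:zero}.
Repeating this and its dual, we obtain a path in \(Y^{[0,0]}\).
This set consists of the cells with \(e\A=\A\), which are pairwise disjoint by the finite type case.
So \(g=1\) after all, and \(n=0\).
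\end{proof}

\begin{proof}[Proof of (3)]
We no longer assume that \(I\) is finite.
Let \(\mathcal{B}\) be a supported heart.
Since nested hearts are equal, it suffices to show that \(\mathcal{B}\subset g\A[n]\).

Suppose \(\Lambda\) is negative definite.
Then the simple objects of a supported heart have independent classes.
Indeed, the two sides of a relation would be a class of non-negative square on which \(B\) is positive.
So we may apply (1) to the sum of the simple objects of \(\mathcal{B}\).

Otherwise, take a finite connected set of simple objects \(E_i\in\mathcal{B}\) whose classes span \(\Lambda_\R\).
Choose real numbers \(m_i>0\) such that \(u=\sum m_i[E_i]\) pairs positively with each \(E_i\) and is orthogonal to no non-zero vector of \(\Lambda\).
By (1), some \(\A'=g\A[n]\) contains all the \(E_i\).
Choose it to minimise \(\sum m_i\operatorname{length}(E_i)\).

Suppose a simple object \(S\in\A'\) has \((u,S)<0\).
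Then \(S\) is spherical and is not one of the \(E_i\).
So it is not both a subobject and a quotient of \(\bigoplus E_i\), and one of the two tilts at \(S\) contains all the \(E_i\).
This tilt changes the weighted length by \((u,S)\), contradicting minimality.
So \(u\) pairs positively with every non-zero object of \(\A'\).

Let \(E\) be any other simple object of \(\mathcal{B}\), and suppose its cohomology \(H^j(E)\) for \(\A'\) is non-zero.
Then \(\Ext^1(E_i,H^jE)\neq0\) for some \(i\), and \(\Hom(E_i,E[j+1])\neq0\) by \eqref{eqn:survive}.
This forces \(j=0\).
\end{proof}

\section{The classes of stable objects}\label{sec:classes}
From now on, \(\D\) is connected.
Fix a component \(\Sigma\subset\Stab(\D)\).
Let \(R\subset\Lambda\) be the set of classes of bricks that are semi-stable for some \(\sigma\in\Sigma\).
It is symmetric, spans \(\Lambda\), and consists of vectors of square at least \(-2\).

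Each slice \(\cP(\phi)\) is a heart of finite length in the subcategory that it generates, so Section~\ref{sec:hearts} applies to it.
Call \(\sigma\) \emph{generic} if \(Z\) sends independent pairs in \(\Lambda\) to \(\R\)-independent pairs.
Generic stability conditions are dense.

\subsection{Wall-crossing}
We begin with a standard comparison (cf.\ \cite[\S~9]{Bri08}).
\begin{lemma}\label{lem:near}
Let \(\sigma=(Z,\cP)\in\Sigma\) and \(m>0\).
For all \(\sigma'=(Z',\cP')\) near \(\sigma\) and all \(E\) with \(|Z(E)|\leq m\), the following hold.
\begin{enumerate}
\item If \(E\) is \(\sigma'\)-semi-stable, then it is \(\sigma\)-semi-stable.
\item If \(E\in\cP(\phi)\) is \(\theta\)-semi-stable for \(\theta=\im(Z'/Z'(E))\), then it is \(\sigma'\)-semi-stable.
\end{enumerate}
\end{lemma}
\begin{proof}
The phases of the \(\sigma\)-semi-stable objects of mass at most \(2m\) form a discrete periodic set.
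Take the distance between \(\cP\) and \(\cP'\) much smaller than its spacing.
In (1), the \(\sigma\)-Harder--Narasimhan (HN) factors of \(E\) have nearly equal phases.
So they have mass at most \(2m\), and hence equal phases.
In (2), the same reasoning shows that the \(\sigma'\)-HN factors of \(E\) lie in \(\cP(\phi)\).
If there were more than one, the first would have \(\theta>0\).
\end{proof}

\begin{proposition}\label{prop:invariance}
For every \(v\in R\) and \(\sigma\in\Sigma\), there is a \(\sigma\)-semi-stable brick of class \(tv\) with \(0<t\leq1\).
If \(v^2=-2\), then \(t=1\).
\end{proposition}
\begin{proof}
Let \(\Omega_v\subset\Sigma\) be the interior of the set of stability conditions with a semi-stable object of class \(v\).
By Proposition~\ref{prop:king} and Lemma~\ref{lem:near}, it contains every \(\sigma\) with a semi-stable brick of class \(v\).
So it is non-empty.

Let \(\sigma\) be in its closure.
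Take a generic \(\sigma'\in\Omega_v\) near \(\sigma\) and a \(\sigma'\)-semi-stable object of class \(v\).
Its stable factors are \(\sigma\)-semi-stable bricks of classes \(t_iv\) with \(\sum t_i=1\).
So \(\sigma\in\bigcap\Omega_{t_iv}\subset\Omega_v\).
Thus \(\Omega_v=\Sigma\), and we have found the required bricks.
The last assertion holds because \(\Lambda\) is even.
\end{proof}

Let \(L\) be the set of vectors of non-negative square in the closure of \(\R_{\geq0}\cdot R\).
Let \(\mathcal{U}\) be the component of the open set \(\{Z\mid\ker Z\cap L=0\}\) that contains the image of \(\Sigma\).
Rays of \((-2)\)-classes accumulate only at isotropic rays.
So the hyperplanes \(Z(\delta)=0\), for \(\delta\in R\) with \(\delta^2=-2\), are locally finite in \(\mathcal{U}\).
Their complement \(\mathcal{U}_0\) is connected.

\begin{proposition}\label{prop:cover}
The central charge map \(\Sigma\to\mathcal{U}_0\) is a covering.
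\end{proposition}
\begin{proof}
Let \(Z\in\mathcal{U}_0\).
For large \(c\), the form \(Q(v)=c|Z(v)|^2-\|v\|^2\) is non-negative on \(R\), and it is negative definite on \(\ker Z'\) for all \(Z'\) in a ball around \(Z\).
So every point of \(\Sigma\) over this ball has the support property with respect to \(Q\).
By \cite[Theorem~1.2]{Bay}, such a point has a neighbourhood that covers the corresponding component of the set of central charges with \(Q\)-negative kernel.
Hence the ball is evenly covered.
\end{proof}

\subsection{A convexity property}
Say that \(Z\) \emph{aligns} \(x\) and \(y\) if \(Z(x)\) is a positive multiple of \(Z(y)\neq0\).

\begin{lemma}\label{lem:aligned}
Suppose \(Z\in\mathcal{U}\) aligns \(x\in L\) and \(y\).
\begin{enumerate}
\item If \(y\in R\) and \(y^2=-2\), then \((x,y)\geq-Z(x)/Z(y)\).
\item If \(y\in L\), then \((x,y)\geq0\).
\end{enumerate}
\end{lemma}
\begin{proof}
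We may assume that \(x\) and \(y\) are independent.
Approximate their rays by the rays of \(x_n,y_n\in R\), with \(y_n=y\) in (1).
For a ray in \(L\), we may assume that the approximating classes all have non-negative square, or are \((-2)\)-classes tending to infinity.
Alignment has real codimension one, so there are \(Z_n\to Z\) in \(\mathcal{U}_0\) that align \(x_n\) and \(y_n\).
By Propositions~\ref{prop:invariance} and~\ref{prop:cover}, after rescaling, \(x_n\) and \(y_n\) are classes of bricks in one slice of some \(\sigma_n\in\Sigma\) over \(Z_n\).

For (1), by continuity we may assume \(Z\in\mathcal{U}_0\), and then that \(\sigma_n\) converges.
The brick of class \(y\) has boundedly many stable factors, with finitely many possible classes.
So the exceptions in Lemma~\ref{lem:bricks}~(3) are finitely many \((-2)\)-classes, which \(x_n\) eventually avoids.
Then \(x_n+(x_n,y)y\) is aligned with \(y\), and (1) follows in the limit.

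For (2), if all the \(x_n\) and \(y_n\) have non-negative square, use Lemma~\ref{lem:bricks}~(2).
Otherwise, say \(y_n^2=-2\).
Apply (1) to \(x\) and \(y_n\), with central charges that align them and tend to \(Z\).
Dividing by \(\|y_n\|\) gives (2) in the limit.
\end{proof}

Define the closed symmetric cone
\[\hL=\{v\in\Lambda_\R\mid Z(v)\neq0\text{ for all }Z\in\mathcal{U}\}\cup\{0\}.\]
It contains \(L\).

\begin{lemma}\label{lem:hull}
\begin{enumerate}
\item For \(Z\in\mathcal{U}\), every non-zero \(v\in\hL\) is a sum of vectors of \(L\) aligned with \(v\).
In particular, Lemma~\ref{lem:aligned} holds with \(\hL\) in place of \(L\), and \(v^2\geq0\).
\item If \(x,y\in\hL\) and \((x,y)>0\), then \(x+y\in\hL\).
\item If \(x\in\hL\), \(y\in R\), and \(0<t<(x,y)\), then \(x+ty\in\hL\).
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), rotate \(Z\) so that \(Z(v)>0\).
The vectors of \(L\) aligned with \(v\) generate a closed convex cone.
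If it does not contain \(v\), take a real functional \(\lambda\) that is non-negative on it and negative on \(v\).
Then \(Z+t\lambda\in\mathcal{U}\) for all \(t\geq0\), and one of these kills \(v\), which is impossible.

If \(Z(x+ty)=0\) with \(t>0\), then \(Z\) aligns \(x\) and \(-y\) with ratio \(t\).
So (2) and (3) follow from Lemma~\ref{lem:aligned}.
\end{proof}

\begin{lemma}\label{lem:interior}
The cone \(\hL\) is zero or has an interior point.
\end{lemma}
\begin{proof}
Assume \(\hL\neq0\).
Take a subspace \(V\) of largest dimension such that \(\hL\cap V\) has an interior point in \(V\).
By Lemma~\ref{lem:hull}~(3), we have \(R\subset V\cup V^\perp\).
Hence \(\Lambda_\R=V\oplus V^\perp\).
Since \(\D\) is connected, it suffices to show that stable objects \(E,F\) with classes in different summands are orthogonal.

Assume \(0\leq\phi(F)-\phi(E)<1\).
From \(\chi(E,F)=0\), we get \(\hom(E,F)=\ext^1(F,E)\).
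If this is non-zero, the phases differ, and there is a non-split extension \(E\to M\to F\).
The stable factors of \(M\) have phases in \([\phi(E),\phi(F)]\).
Those in the summand of \(E\) add up to the class of \(E\), so they have phase \(\phi(E)\), and similarly for \(F\).
So the first HN factor of \(M\) has the phase and the class of \(F\).
It maps isomorphically to \(F\), which splits the extension.
\end{proof}

\subsection{Two kinds of components}
Call a cone \emph{acute} if it spans \(\Lambda_\R\) and any two of its vectors pair non-negatively.
An acute cone contains no line.
Call \(\Sigma\) \emph{gapped} if \(\hL=C\cup-C\), where \(C\) is zero or an acute closed convex cone.
Call \(\Sigma\) \emph{dense} if \(\Lambda\) has signature \((2,n)\) and \(\hL=\{v\mid v^2\geq0\}\).

\begin{proposition}\label{prop:dichotomy}
Every component \(\Sigma\) is gapped or dense.
If it is dense, then none of its points has a phase gap, and \(L\) is not contained in \(C\cup-C\) for any acute closed cone \(C\).
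\end{proposition}
\begin{proof}
Assume \(\hL\neq0\).
The interior points of \(\hL\) have positive square.

Suppose first that no interior point is orthogonal to a non-zero vector of \(\hL\).
Fix an interior point \(x\), and set \(C=\{y\in\hL\mid(x,y)\geq0\}\).
Let \(y,z\in C\) be non-zero.
By Lemma~\ref{lem:hull}~(2), the point \(x+ty\) is interior for all \(t\geq0\).
So \((x+ty,z)\) stays positive, and \(x+ty+tz\in\hL\).
Letting \(t\to\infty\) gives \((y,z)\geq0\) and \(y+z\in C\).
So \(\Sigma\) is gapped.

Suppose now that an interior point \(x\) is orthogonal to a non-zero \(y\in\hL\).
Add to \(y\) a small interior vector that pairs positively with it, and adjust \(x\).
Then \(y^2>0\).
Applying Lemma~\ref{lem:hull}~(2) to \(x\pm\epsilon y\) and \(\pm ty\) shows that \(\hL\) contains the positive definite plane \(\Pi\) spanned by \(x\) and \(y\).

Fix a non-zero \(u\in\Pi^\perp\), and consider the non-zero \(q\in\Pi\) with \(q+u\in\hL\).
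Large multiples of \(x\) are among them.
We may add to such a \(q\) any vector of \(\Pi\) at an acute angle to it.
By repeating this, we reach every vector longer than \(q\).
So there is a least \(\rho\geq0\) such that \(q+u\in\hL\) for all \(|q|\geq\rho\), and no \(q\) with \(0<|q|<\rho\) has this property.
We have \(\rho>0\), since \(\hL\) contains no three-dimensional subspace.
If \(\rho^2+u^2>0\), two nearby points \(q+u\) with \(|q|=\rho\) pair positively, and their midpoint gives a contradiction.
So \(u^2\leq-\rho^2\).
Thus \(\Pi^\perp\) is negative definite and \(\Sigma\) is dense.

Finally, let \(\Sigma\) be dense and \(Z\in\mathcal{U}\).
By Lemma~\ref{lem:hull}~(1), the set \(Z(L)\) meets every ray in \(\C\), so the phases are dense.
If \(L\subset C\cup-C\), then by connectedness of the circle, \(Z\) aligns some \(x\in L\cap C\) and \(y\in L\cap-C\).
By Lemma~\ref{lem:aligned}, they are orthogonal.
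As \(\ker Z\) is negative definite, they are proportional.
So \(C\) contains a line, which is impossible.
\end{proof}

\section{The topology of the stability manifold}\label{sec:topology}
\subsection{Gapped components}
Let \(\Br\) be the Artin group of a heart of finite length.
Let \(\mathfrak{S}\) be the set of pairs \((g,J)\) with \(g\in\Br\) and \(J\) of finite type.
Order it so that the elements below \((g,J)\) are the \((g\dot w,J')\), where \(J'\subset J\) and \(w\in W_J\) is shortest in \(wW_{J'}\).
This is the face poset of the universal cover of the Salvetti complex.

\begin{theorem}[{\cite[Theorem~1.1 and \S~2.3]{OAI}}]\label{thm:kpi1}
For a finitely generated Artin group, the order complex of \(\mathfrak{S}\) is contractible.
\end{theorem}
The same holds with infinitely many generators, because a compact subset of the Salvetti complex involves only finitely many of them.

Let \(\A\) be a supported heart.
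For \((g,J)\in\mathfrak{S}\), consider the central charges such that, for some \(c>0\),
\[Z(gS_j)\in\R_{<0}\text{ for }j\in J,\qquad\im Z(gS_i)\geq c\|gS_i\|\text{ for }i\notin J.\]
They form a convex set.
It contains \(-B+iB'\), where \(B\) supports \(g\A\) and \(B'\) is its average under the group generated by the reflections in the \(gS_j\).

Each such \(Z\) is a stability function on \(g\A\).
For a stable \(E\notin g\N_J\), the part of its class outside \(J\) is bounded by a multiple of \(\im Z(E)\).
Since \((E,E)\geq-2\) and \(\R^J\) is negative definite, we get
\begin{equation}\label{eqn:support}
\|E\|\leq c'\im Z(E)
\end{equation}
for a constant \(c'\).
The stable objects in \(g\N_J\) have finitely many classes.
So we obtain a set of stability conditions \(\cZ(g,J)\subset\Stab(\D)\).
These sets are pairwise disjoint by Theorem~\ref{thm:artin}~(2); recall that \(I\) is of finite type if \(\Lambda\) is negative definite.
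Let \(\cZ\) be their union.

\begin{lemma}\label{lem:Z}
The set \(\cZ\) is open and contractible.
\end{lemma}
\begin{proof}
Let \(O(g,J)\) be the union of the strata indexed by the elements less than or equal to \((g,J)\).
We first show that it is a neighbourhood of each \(\sigma\in\cZ(g,J)\).
Assume \(g=1\).
By \eqref{eqn:support}, the integers are isolated among the phases of \(\sigma\).
So the heart of a nearby \(\sigma'\) is the tilt of \(\A\) at a torsion class in \(\cP(1)=\N_J\).
For small \(\eta>0\), the functional \(\theta=\im Z'-\eta\re Z'\) is interior to the chamber of some \(w\in W_J\).
It is negative on the torsion class and positive on the torsion-free objects of \(\N_J\).
By Lemma~\ref{lem:tilt}, the heart of \(\sigma'\) is \(\dot w\A\).

Let \(J'\) be the set of \(j\in J\) with \(\im Z'(w\alpha_j)=0\).
For these \(j\), the root \(w\alpha_j\) is positive.
So \(\sigma'\in\cZ(\dot w,J')\subset O(1,J)\), as required.
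It follows that every \(O(g,J)\) is open.

The central charge map is injective on \(O(g,J)\), since the restriction of \(\im Z\) to \(g\N_J\) determines the coset \(wW_{J'}\).
Its image is star-shaped about any point of \(\cZ(g,J)\), since the segment towards such a point stays in one stratum until its end.
So \(O(g,J)\) is contractible.
By McCord's theorem \cite[Theorems~2 and~6]{McC}, a continuous map to a poset is a weak equivalence if the pre-images of all principal lower sets are contractible.
So the manifold \(\cZ\) is weakly equivalent to the order complex of \(\mathfrak{S}\), and we apply Theorem~\ref{thm:kpi1}.
\end{proof}

\begin{proposition}\label{prop:gapped}
If \(\Stab(\D)\) has a gapped component \(\Sigma\), then \(\Stab(\D)=\Sigma\), and it is contractible.
\end{proposition}
\begin{proof}
Let \(\Sigma^\circ\subset\Sigma\) be the set where \(\im Z\) does not vanish on \(L\setminus0\).
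By Lemma~\ref{lem:hull}~(1), this is the same as asking that it does not vanish on \(C\setminus0\).
For any \(\sigma\in\Sigma\), the set \(Z(C)\) is zero or a closed sector of angle less than \(\pi\).
So \(\Sigma^\circ\neq\emptyset\).

Let \(\sigma\in\Sigma^\circ\).
Only finitely many \(v\in R\) have \(\im Z(v)=0\), and \(|\im Z(v)|/\|v\|\) is bounded below on the others.
So the heart of \(\sigma\) is supported, by the imaginary part of a multiple of a small rotation of \(Z\).
The simple objects of phase \(1\) are spherical and finite in number.
They are of finite type, since otherwise Lemma~\ref{lem:bricks}~(1) would give bricks of unbounded length in \(\cP(1)\).

Define \(\cZ\) using one such heart.
By Theorem~\ref{thm:artin}~(3), we have \(\Sigma^\circ\subset\bigcup_n\cZ[n]\).
Conversely, \(\cZ\subset\Sigma\) since it is connected, and then \(\cZ\subset\Sigma^\circ\) by \eqref{eqn:support} and Proposition~\ref{prop:invariance}.
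By Theorem~\ref{thm:artin}~(2), the open sets \(\cZ[n]\) are pairwise disjoint, unless \(\Lambda\) is negative definite.
In that case they coincide, because \(\A[-1]=\dot w\A\) for the longest element \(w\).

If \(C=0\), then \(\Sigma=\Sigma^\circ\), so \(\Sigma=\cZ\) by connectedness.
If \(C\neq0\), consider the pairs \((\sigma,t)\in\Sigma\times\R\) such that rotating \(\sigma\) by \(t\) gives a point of \(\cZ\).
They form an open set homeomorphic to \(\cZ\times\R\).
For fixed \(\sigma\), the rotations that land in \(\Sigma^\circ\) form the integer translates of one open interval, and exactly one translate lands in \(\cZ\).
So the projection to \(\Sigma\) has non-empty convex fibres, and it is a homotopy equivalence.
In both cases, \(\Sigma\) is contractible.

Let \(\Sigma'\) be any component.
If it is gapped, it also contains \(\cZ\), by Theorem~\ref{thm:artin}~(3), and equals \(\Sigma\).
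It remains to see that it is not dense.
By Theorem~\ref{thm:artin}~(1), every brick lies in some \(g\A[n]\).
It is therefore semi-stable at a point of \(\Sigma\) with purely imaginary central charge.
So the cone \(L\) of \(\Sigma'\) lies in \(C\cup-C\), and Proposition~\ref{prop:dichotomy} applies.
\end{proof}

Propositions~\ref{prop:dichotomy} and~\ref{prop:gapped} prove cases (1) and (2) of Theorem~\ref{thm:main}.

\subsection{Categories without spherical objects}
\begin{proposition}\label{prop:nosphericals}
If \(\D\) has no spherical objects and \(\Stab(\D)\neq\emptyset\), then \(\Stab(\D)\) is contractible.
\end{proposition}
\begin{proof}
We may assume that all components are dense.
For each of them, \(\mathcal{U}_0=\mathcal{U}\) is one of the two conjugate components of the set of central charges with negative definite kernel.
This space retracts onto an orbit of the circle of rotations.
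Since \([2]\) acts freely, \(\Sigma\) is its universal cover, and is contractible.

To prove connectedness, take generic \(\sigma\) and \(\tau\) in two components, with \(Z_\tau=Z_\sigma\) or \(Z_\tau=\overline{Z_\sigma}\).
Write \(e(E)=\ext^1(E,E)\).
Suppose \(E\) is stable for one of them but not for the other.
We claim that its stable factors \(F\) for the other have \(e(F)<e(E)\).

Indeed, by genericity, a stable factor \(F\) of an HN factor \(H\) satisfies
\[2\leq e(F)=(F,F)+2\leq(H,H)+2\leq e(H).\]
The Mukai lemma \cite[Lemma~2.7]{HMS} gives \(\sum e(H)\leq e(E)\).
So the claim can fail only if \(E\) is strictly semi-stable with \((E,E)=0\).
Then its non-isomorphic stable factors are orthogonal, so they are all isomorphic to one \(F\).
The composite \(E\to F\to E\) now shows that \(E\) is not a brick.
This proves the claim.

Hence the set \(\mathcal{S}\) of objects stable for both \(\sigma\) and \(\tau\) generates \(\D\).
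If \(E,F\in\mathcal{S}\) are not shifts of each other and \(\Hom(E,F)\neq0\), then \(\phi(F)-\phi(E)\in(0,2)\) for both stability conditions.

Suppose \(Z_\tau=Z_\sigma\).
Then \(\phi_\sigma-\phi_\tau\) is even on \(\mathcal{S}\), and it is constant because \(\D\) is connected.
Shift \(\tau\) to make it zero.
Suppose some object is stable for only one of the two, and take one with \(e\) least.
Its stable factors for the other lie in \(\mathcal{S}\) and have the same phases for both, which is impossible.
So \(\sigma=\tau\).

Suppose \(Z_\tau=\overline{Z_\sigma}\).
Then each object of \(\mathcal{S}\) has a unique shift with \(\phi_\sigma+\phi_\tau=0\).
Between two distinct such objects, \(\Hom^*\) is concentrated in degree \(1\).
So they form a simple-minded collection, and are the simple objects of a heart of finite length.
Their classes generate an acute cone; let \(C\) be its closure.
By Theorem~\ref{thm:artin}~(1), every brick lies in a shift of this heart.
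So \(L\subset C\cup-C\), contradicting Proposition~\ref{prop:dichotomy}.
\end{proof}

\section{Non-algebraic K3 surfaces}\label{sec:k3}
Let \(X\) be a non-algebraic K3 surface.
Then \(D^b(X)=D^b\operatorname{Coh}(X)\) is a connected 2-Calabi--Yau category \cite[\S~4]{HMS}.
If \(X\) has algebraic dimension zero, then \(\Pic X\) is negative definite.
Otherwise \(X\) has an elliptic fibration, and \(\Pic X\) is negative semi-definite with the fibre class in its radical \cite[Chapter~17]{Huy}.
In both cases, \(\Lambda\) has exactly one positive direction.

\begin{proof}[Proof of Theorem~\ref{thm:k3}]
By Theorem~\ref{thm:main}~(2), we only have to decide when \(\Stab(X)\) is empty.

Suppose \(X\) has algebraic dimension zero.
We use Bridgeland's construction.
Choose a K\"ahler class \(\omega\) such that \(\omega^2>2\) is rational and \(\omega\cdot\Pic X\subset\mathbf{Q}\).
Tilt \(\operatorname{Coh}(X)\) at \(\omega\)-slope zero, and on Mukai vectors set
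\[Z(r,c,s)=r\omega^2/2-s+i\,\omega\cdot c.\]
A slope stable sheaf has \(c^2-2rs\geq-2\) and \(c^2\leq0\), so \(s\leq1\) and \(\re Z>0\).
Hence \(Z\) is a stability function on the tilted heart, as in \cite[Lemma~6.2]{Bri08}.
Its image is discrete, so the proof of \cite[Proposition~7.1]{Bri08} gives the HN property.
The real and imaginary parts of \(\exp(i\omega)\) span a positive plane in a space of signature \((2,20)\) that contains \(\Lambda\).
So \(\ker Z\) is negative definite.
Since stable objects have square at least \(-2\), the support property follows.

Suppose \(X\) has algebraic dimension one, and let \(F\) be a smooth fibre.
Then \(\mathcal{O}_F\) is a brick whose class in \(\Lambda\) is zero.
If \(\Stab(X)\) were non-empty, there would be a supported heart.
By Theorem~\ref{thm:artin}~(1), some supported heart would contain \(\mathcal{O}_F\), which is impossible.
\end{proof}

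\begin{remark}
Suppose \(X\) has algebraic dimension zero, and let \(\A\) be a supported heart.
By Theorem~\ref{thm:artin}, the group \(\Br\times\Z\) acts simply transitively on the supported hearts.
So every auto-equivalence of \(D^b(X)\) is uniquely the product of an element of \(\Br\times\Z\) and an auto-equivalence preserving \(\A\).
By Lemma~\ref{lem:bricks}~(1), every spherical object has the form \(gS_i[n]\).
\end{remark}

\begin{remark}
In algebraic dimension one, it is possible to allow central charges that factor through the Mukai vector and do not vanish on the fibre class.
These are not numerical in our sense, and Theorem~\ref{thm:k3} says nothing about them.
\end{remark}

\end{document}
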